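# The Marstrand–Mattila criterion in Carnot groups: homology of tangents and counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Radon measure on a Carnot group that has positive lower and finite upper $h$-density, and whose tangent measures are Haar measures of homogeneous subgroups. We prove, with no assumption on these subgroups, that at almost every point all the tangents define the same class in Lie algebra homology, up to sign. This contains the co-normal criterion of Antonelli and Merlo. It also shows that measures with complemented tangents are carried by intrinsic Lipschitz graphs.

The tangent subgroup itself need not be unique, even when it is complemented. Uniqueness holds in all dimensions exactly when the group is abelian or $\mathbb H^1$. In $\mathbb H^n$ it holds exactly for $h\le 2$ and $h\ge n+2$. In the remaining dimensions the counterexamples have density one, so Preiss's theorem fails in $\mathbb H^n$ for every $n\ge2$ and every homogeneous distance.

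## 1. Introduction

Suppose that a Radon measure on $\mathbb R^n$ has, at almost every point, positive lower and finite upper $h$-density, and that each of its tangent measures is a multiple of Lebesgue measure on an $h$-plane. The plane may depend on the sequence of scales. The theorem of Marstrand and Mattila says that almost everywhere it does not, and that the measure is rectifiable; see [Ma, Chapter 16]. This is the last step in Preiss's proof that measures with a density are rectifiable [Pr].

In a Carnot group $\mathbb G$, planes are replaced by homogeneous subgroups. Let $\mathfrak M(h)$ be the set of *flat measures*, that is, nonzero Haar measures of homogeneous subgroups of homogeneous dimension $h$. The following notions come from [Me2]; the notation is recalled in Section 2.

**Definition 1.1.** A Radon measure $\phi$ on $\mathbb G$ is *$\mathscr P_h^*$-rectifiable* if, for $\phi$-almost every $x$,
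$$0<\Theta^h_*(\phi,x)\le\Theta^{h,*}(\phi,x)<\infty\qquad\text{and}\qquad \mathrm{Tan}_h(\phi,x)\subseteq\mathfrak M(h).$$
The supports of the elements of $\mathrm{Tan}_h(\phi,x)$ are the *tangent subgroups* at $x$. The measure is *$\mathscr P_h$-rectifiable* if, in addition, the tangent subgroup is unique at almost every point.

We say that *the Marstrand–Mattila criterion holds for $(\mathbb G,h)$* if every $\mathscr P_h^*$-rectifiable measure on $\mathbb G$ is $\mathscr P_h$-rectifiable.

Merlo [Me2] proved the criterion in codimension one. Antonelli and Merlo [AM1] proved uniqueness when every tangent subgroup is *co-normal*, meaning that it has a normal complementary subgroup. Merlo, Mourgoglou and Puliatti [MMP] treated the parabolic space. The case of complemented tangents is left open in [AM1], where it is also suggested that the criterion should hold for tangents with a horizontal complement.

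### 1.1 Results

Let $\nu$ be a flat measure, whose support has an $m$-dimensional Lie algebra $\mathfrak v$. Put $\xi(\nu):=v_1\wedge\dots\wedge v_m$, where $v_1,\dots,v_m\in\mathfrak v$ span a parallelepiped of $\nu$-measure one. This $m$-vector is defined up to sign, and it is a cycle in the Lie algebra homology of $\mathfrak g$.

Two flat measures $\nu,\nu'$ are *homologous* if they have the same $m$ and, for a suitable choice of signs,
$$\omega(\xi(\nu))=\omega(\xi(\nu'))\qquad\text{for every closed left-invariant $m$-form }\omega .$$
Our first result needs no algebraic hypothesis.

**Theorem 1.2 (Homological Marstrand–Mattila criterion).** *Let $\phi$ be a $\mathscr P_h^*$-rectifiable measure on a Carnot group. For $\phi$-almost every $x$, the set $\mathrm{Tan}_h(\phi,x)$ is compact and connected, and any two of its elements are homologous.*

Call a homogeneous subgroup $\mathbb V$, with Haar measure $\nu\in\mathfrak M(h)$, *rigid* if every element of $\mathfrak M(h)$ that is homologous to $\nu$ and close enough to $\nu$ has support $\mathbb V$. This does not depend on the normalization of $\nu$.

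**Theorem 1.3.** *Let $\phi$ be a $\mathscr P_h^*$-rectifiable measure on a Carnot group.*

1. *Suppose that at almost every point at least one tangent subgroup is complemented. Then at almost every point all the tangent subgroups have the same complements, and $\phi$ is concentrated on countably many compact intrinsic Lipschitz graphs. If the complements can be taken normal, these graphs are Lipschitz images of compact subsets of co-normal subgroups.*
2. *Suppose that at almost every point at least one tangent subgroup is rigid. Then $\phi$ is $\mathscr P_h$-rectifiable. If these subgroups are also complemented, the tangent measure is unique and the density exists almost everywhere.*
3. *Co-normal subgroups, subgroups of codimension one, and all complemented subgroups of $\mathbb H^n$ are rigid.*

Theorem 1.3 contains the main theorem of [AM1], and it needs only one co-normal tangent at each point. Item 1 gives the rectifiability half of the complemented problem in every Carnot group. The uniqueness half is false, already in the two non-abelian Carnot groups of dimension four.

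**Theorem 1.4 (Complemented tangents need not be unique).** *Let $(\mathbb G,h)$ be $(\mathbb H^1\times\mathbb R,3)$ or $(\mathbb E,4)$, where $\mathbb E$ is the Engel group. There is a nonzero $\mathscr P_h^*$-rectifiable measure on $\mathbb G$ with infinitely many tangent subgroups at almost every point, all admitting one fixed complement. In $\mathbb H^1\times\mathbb R$ the tangent subgroups are normal and the complement is horizontal.*

These two examples lead to a complete list of the groups in which the criterion is true.

**Theorem 1.5 (Classification).** *The Marstrand–Mattila criterion holds for $(\mathbb G,h)$ for every $h$ if and only if $\mathbb G$ is abelian or isomorphic to $\mathbb H^1$.*

In Heisenberg groups we decide every dimension.

**Theorem 1.6 (Heisenberg groups and Preiss's theorem).** *The Marstrand–Mattila criterion holds for $(\mathbb H^n,h)$ if and only if $h\le2$ or $h\ge n+2$. Moreover, let $3\le h\le n+1$ and let $d$ be any left-invariant homogeneous distance on $\mathbb H^n$. There is a nonzero $\mathscr P_h^*$-rectifiable measure $\phi$ such that, for $\phi$-almost every $x$,*
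$$\lim_{r\to0}\frac{\phi(B(x,r))}{r^h}=1$$
*and there are infinitely many tangent subgroups at $x$.*

The density problem of [Me2] asks whether the existence of a density implies $\mathscr P$-rectifiability. For the Korányi distance the answer is positive in $\mathbb H^1$ (see [AM1]), and in $\mathbb H^n$ for $h=2n+1$ [Me1, Me2]. Theorem 1.6 shows that for $n\ge2$ the answer is negative, whatever the distance. For $h\ge n+2$ it reduces the problem to the flatness of tangents, which we do not address. We also do not prove that, in a general group, every non-rigid subgroup gives rise to a counterexample.

Several ideas used here have earlier sources.

- The proof of Theorem 1.2 approximates the measure by smooth manifolds at every scale, following Reifenberg [Re]. We define them as zero sets, as in [FMN]. Controlling the holes of such an approximation by their measure is also central in Bate's work [Ba].
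- Determining a blow-up through a current appears in [Me2] in codimension one, and in Vittone's Rademacher theorem in $\mathbb H^n$ [Vi]. Lemma 4.2 is a version of an algebraic result of [Vi]. Closed left-invariant forms of a given weight play a similar role in [KMX].
- The existence of the density for $\mathscr P_h$-rectifiable measures with complemented tangents was proved in [AM2].
- The counterexamples use corrugations in the style of Nash [Na]. The effect of enclosed area on the measure of vertical curves was studied in [Ko, AY]. Intrinsic Lipschitz graphs with many blow-ups were built in [JNV]; those blow-ups are not subgroups, so they do not bear on the criterion.

## 2. Preliminaries

### 2.1 Carnot groups

Let $\mathbb G$ be a Carnot group with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_\kappa$, layer projections $\pi_i$ and dilations $\delta_r$. We identify $\mathbb G$ with $\mathfrak g$ by the exponential map. We fix a scalar product for which the layers are orthogonal; it induces a left-invariant Riemannian metric.

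We also fix a left-invariant homogeneous distance $d$ and put $\|x\|=d(0,x)$. The closed and open $r$-neighbourhoods of a point or set $A$ for $d$ are $B(A,r)$ and $U(A,r)$.

Homogeneous subgroups $\mathbb V$ correspond to graded subalgebras $\mathfrak v$, and their Haar measures are the multiples of Lebesgue measure on $\mathfrak v$. Two homogeneous subgroups $\mathbb V,\mathbb L$ are complementary exactly when $\mathfrak v\oplus\mathfrak l=\mathfrak g$.

A set $\Gamma$ is an *intrinsic Lipschitz graph* if, for some complementary pair $\mathbb V,\mathbb L$ and some $c>0$,
$$\operatorname{dist}(x^{-1}y,\mathbb L)\ge c\,d(x,y)\qquad\text{for all }x,y\in\Gamma. \tag{2.1}$$
By homogeneity, this is equivalent to the cone condition of [FS].

Given a homogeneous subgroup $\mathbb V$, every $y\in\mathbb G$ can be written uniquely as $y=v\cdot n$ with $v\in\mathbb V$ and $n\in\mathfrak v^\perp$. Indeed, the Baker–Campbell–Hausdorff formula determines $v$ and $n$ one layer at a time. They are polynomials in $y$ and in the orthogonal projection onto $\mathfrak v$.

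Let $N_{x\mathbb V}(y)\in\mathfrak v^\perp$ be the component $n$ of $x^{-1}y$. This map depends only on the coset $x\mathbb V$, and it vanishes exactly there. It depends continuously on $(x,\mathbb V)$ in $C^\infty_{\rm loc}$, and
$$N_{a\,\delta_r(x\mathbb V)}(a\,\delta_ry)=\delta_rN_{x\mathbb V}(y). \tag{2.2}$$

### 2.2 Densities and tangents of Radon measures

We fix a metric inducing weak convergence of Radon measures, and write
$$\phi_{x,r}(A):=r^{-h}\phi(x\,\delta_rA).$$
The set $\mathrm{Tan}_h(\phi,x)$ consists of the limit points of $\phi_{x,r}$ as $r\to0$. The densities $\Theta^h_*(\phi,x)$ and $\Theta^{h,*}(\phi,x)$ are the lower and upper limits of $\phi_{x,r}(B(0,1))$.

A flat measure $\nu$ satisfies $\nu_{z,s}=\nu$ for every $z$ in its support and every $s>0$. In particular it does not charge $\{\|y\|=1\}$, so $\nu\mapsto\nu(B(0,1))$ is continuous on $\mathfrak M(h)$.

Flat measures converge exactly when their Lie algebras and their normalizing constants converge. Hence the set $\mathcal K_{\vartheta,m}$ of those $\nu\in\mathfrak M(h)$ with topological dimension $m$ and $\vartheta^{-1}\le\nu(B(0,1))\le\vartheta$ is compact.

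Call $x$ a *flat point* of $\phi$ if every sequence $r_i\to0$ has a subsequence along which $\phi_{x,r_i}$ converges to an element of $\mathfrak M(h)$. By weak compactness, this is equivalent to the two conditions in Definition 1.1 at $x$.

At a flat point, $\mathrm{Tan}_h(\phi,x)$ is the limit set of a continuous curve that is precompact as $r\to0$. It is therefore compact and connected, and it lies in a single $\mathcal K_{\vartheta,m}$.

We use two standard facts about measures with positive lower and finite upper density almost everywhere. The Lebesgue differentiation theorem holds for them [HKST, Section 3.4]. Consequently, restriction to a Borel set does not change the limits of blow-ups at almost any point of that set [AM1, Section 2.2].

### 2.3 Closed left-invariant forms

A left-invariant form $\omega$ has *weight* $h$ if $\delta_r^*\omega=r^h\omega$. The weight components of a closed form are closed. Only the component of weight $h$ pairs nontrivially with $\xi(\nu)$ for $\nu\in\mathfrak M(h)$. If $\nu$ has support $\mathbb V$, oriented by $\xi(\nu)$, then
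$$\int_{\mathbb V}f\,\omega=\omega(\xi(\nu))\int f\,d\nu\qquad\text{for }f\in C_c(\mathbb G). \tag{2.3}$$

**Lemma 2.1.** *Let $\mathfrak l$ be a subalgebra of codimension $m$ in a nilpotent Lie algebra $\mathfrak g$. Let $\omega_{\mathfrak l}$ be the pullback to $\mathfrak g$ of a volume form on the vector space $\mathfrak g/\mathfrak l$. Then $\omega_{\mathfrak l}$ is closed. In particular, every left-invariant form of degree $\dim\mathfrak g-1$ is closed.*

*Proof.* Let $Y\in\mathfrak l$. Then $\iota_Y\omega_{\mathfrak l}=0$. Also $L_Y\omega_{\mathfrak l}=0$, because $\operatorname{ad}Y$ acts on $\mathfrak g/\mathfrak l$ with trace zero. Cartan's formula gives $\iota_Y\mathrm d\omega_{\mathfrak l}=0$. Thus $\mathrm d\omega_{\mathfrak l}$ descends to an $(m+1)$-form on an $m$-dimensional space, and so it vanishes. For the last statement, take $\mathfrak l$ to be a line. ∎

Applied to $\mathfrak v$, the last statement shows that $\xi(\nu)$ is a cycle. Note also that, if $\mathfrak l$ has codimension $\dim\mathfrak v$,
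$$\omega_{\mathfrak l}(\xi(\nu))\neq0\iff\mathfrak v\oplus\mathfrak l=\mathfrak g. \tag{2.4}$$

## 3. The homological Marstrand–Mattila criterion

In this section we prove Theorem 1.2. We approximate $\phi$ at scale $2^{-k}$ by an oriented manifold, and we join consecutive approximations by a cobordism. By Stokes' theorem, the restrictions of a closed form $\omega$ to these manifolds converge to a measure $g_\omega\phi$. At a Lebesgue point $x$ of $g_\omega$, every tangent $\nu$ then satisfies $\omega(\xi(\nu))=g_\omega(x)$.

The argument uses only the grading of $\mathfrak g$, so it applies to all graded groups, including the parabolic space.

### 3.1 Coherent orientations

By Section 2.2 and Egorov's theorem, it suffices to prove the theorem at almost every point of a compact set $E$ of flat points such that, for some $\mathcal K=\mathcal K_{\vartheta,m}$,
$$\lim_{r\to0}\ \sup_{x\in E}\operatorname{dist}(\phi_{x,r},\mathcal K)=0. \tag{3.1}$$

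Put $r_k=2^{-k}$ and $\Delta_{x,k}(y)=x\,\delta_{r_k}y$. For $x\in E$, choose $\mu^k_x\in\mathcal K$ nearest to $\phi_{x,r_k}$. Let $\mathbb V^k_x$ be its support, and let $\tau^k_x$ be a unit $m$-vector orienting $\mathbb V^k_x$.

**Lemma 3.1.** *Let $k_i\to\infty$, $l_i\in\{k_i,k_i+1\}$ and $x_i,y_i\in E$. Suppose that $z_i:=\Delta_{x_i,k_i}^{-1}(y_i)$ is bounded and that $\mu^{k_i}_{x_i}$ converges to a measure $\nu$ with support $\mathbb V$. Then*
$$\phi_{x_i,r_{k_i}}\rightharpoonup\nu,\qquad \mu^{l_i}_{y_i}\rightharpoonup\nu,\qquad \operatorname{dist}(z_i,\mathbb V)\to0 .$$

*Proof.* The first claim follows from (3.1). Pass to a subsequence along which $z_i\to z$ and $s=r_{l_i}/r_{k_i}$ is constant. Then
$$\phi_{y_i,r_{l_i}}=(\phi_{x_i,r_{k_i}})_{z_i,s}\rightharpoonup\nu_{z,s}.$$
By (3.1) this limit belongs to $\mathcal K$, so its support contains $0$. Hence $z\in\mathbb V$ and $\nu_{z,s}=\nu$. ∎

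By Lemma 3.1 and compactness, $\min_\pm|\tau^k_x\pm\tau^l_y|$ tends to $0$ as $k\to\infty$, uniformly over
$$x,y\in E,\qquad d(x,y)\le20r_k,\qquad l\in\{k,k+1\}. \tag{3.2}$$
Fix $k_0$ such that this minimum is less than $1/10$ for $k\ge k_0$. Splitting $E$ into finitely many compact pieces, we may assume $\operatorname{diam}E\le r_{k_0}$.

Fix $x_0\in E$. Choose the sign of $\tau^{k_0}_x$ so that it is within $1/10$ of $\tau^{k_0}_{x_0}$. Then, inductively, choose the sign of $\tau^{k+1}_x$ so that it is within $1/10$ of $\tau^k_x$.

By induction on $k$, the triangle inequality gives $|\tau^k_x-\tau^l_y|\le3/10$ in the range (3.2). This forces the minimum above to be attained with the minus sign, which restores the bound $1/10$ and closes the induction. Therefore
$$|\tau^k_x-\tau^l_y|\to0\quad\text{as $k\to\infty$, uniformly over (3.2).} \tag{3.3}$$

### 3.2 Approximating manifolds

Fix a smooth function $\chi\ge0$ that equals $1$ on $B(0,9)$ and is supported in $B(0,10)$. For each $k$, take a maximal $r_k$-separated set $\{x_j\}\subseteq E$. Normalize the functions $\chi\circ\Delta_{x_j,k}^{-1}$ to a partition of unity $\{\theta_j\}$ on $U(E,8r_k)$.

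This partition has bounded overlap. After composition with any $\Delta_{x,k}$, its derivatives of each order are bounded on $U(0,8)$, independently of $x\in E$ and $k$. Define
$$F_k:=\sum_j\theta_j\,N_{x_j\mathbb V^k_{x_j}},\qquad A_k:=\sum_j\theta_j\,P_j^\perp ,$$
where $P_j^\perp$ is the orthogonal projection onto $(\mathfrak v^k_{x_j})^\perp$.

On $U(E,4r_k)\times[0,1]$, put
$$F_{k,t}=(1-t)F_k+tF_{k+1},\qquad A_{k,t}=(1-t)A_k+tA_{k+1}.$$
Let $\Pi_{k,t}(y)$ be the spectral projection of the symmetric map $A_{k,t}(y)$ associated with the eigenvalues larger than $1/2$. It commutes with dilations, since each $P_j^\perp$ preserves the layers. Set
$$S_k:=\{(y,t)\in U(E,3r_k)\times[0,1]:\ \Pi_{k,t}(y)F_{k,t}(y)=0\},$$
and let $\Sigma_{k,t}\subseteq\mathbb G$ be the slice of $S_k$ at $t$.

**Proposition 3.2.** *For large $k$, the set $S_k$ is a smooth $(m+1)$-manifold whose boundary lies in $\{t=0\}\cup\{t=1\}$, and $t$ is a submersion on it. Its slices can be oriented continuously so that the following hold.*

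1. *$\Sigma_{k,1}=\Sigma_{k+1,0}$ in $U(E,3r_{k+1})$, as oriented manifolds.*
2. *Suppose that $k_i\to\infty$, $x_i\in E$, and $\tau^{k_i}_{x_i}$ converges to an orientation $\tau$ of $\mathbb V$. Then the rescaled manifolds $(\Delta_{x_i,k_i}^{-1}\times\mathrm{id})(S_{k_i})$ converge in $U(0,3)\times[0,1]$ to $\mathbb V\times[0,1]$ as $C^1$ graphs. The orientations of the slices converge to $\tau$.*
3. *If $D\subseteq B(E,2r_k)$, then $S_k\cap(D\times[0,1])$ is covered by $M$ sets of the form $B(x,\frac52r_k)\times[0,1]$ with $x\in E$, where*
$$Mr_k^h\le C\phi(B(D,r_k/4)).$$

*Here $C$ does not depend on $k$ or $D$.*

*Proof.* Take a sequence as in item 2, and write $\Delta_i=\Delta_{x_i,k_i}$. Passing to a subsequence, we may assume that $\mu^{k_i}_{x_i}$ converges. Let $P^\perp$ be the orthogonal projection onto $\mathfrak v^\perp$.

The net points of levels $k_i$ and $k_i+1$ that contribute on $U(x_i,4r_{k_i})$ lie within $14r_{k_i}$ of $x_i$. By Lemma 3.1, their rescaled cosets converge uniformly to $\mathbb V$. Using (2.2) and the bounds on the partitions of unity, we get
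$$\tilde F_i:=\delta_{1/r_{k_i}}F_{k_i,t}\circ\Delta_i\to N_{\mathbb V},\qquad A_{k_i,t}\circ\Delta_i\to P^\perp$$
in $C^\infty_{\rm loc}(U(0,4)\times[0,1])$. Hence $\tilde\Pi_i:=\Pi_{k_i,t}\circ\Delta_i$ is smooth near $B(0,3)\times[0,1]$ for large $i$, and it converges smoothly to $P^\perp$.

For large $i$, the map $P^\perp$ is injective on the range of $\tilde\Pi_i$. So the rescaled $S_{k_i}$ is the zero set of the $\mathfrak v^\perp$-valued map $P^\perp\tilde\Pi_i\tilde F_i$. In the coordinates $y=v\cdot n$, this map converges to $n$ in $C^1$. By the implicit function theorem, near $B(0,3)\times[0,1]$ its zero set is a graph $n=n_i(v,t)$ with $n_i\to0$ in $C^1$.

Every sequence $(x_i,k_i)$ with $k_i\to\infty$ has a subsequence of this kind. So for large $k$, the set $S_k$ is a manifold as claimed. Moreover, let $y\in\Sigma_{k,t}$ and $x\in E\cap U(y,3r_k)$. The tangent space of $\Sigma_{k,t}$ at $y$, translated to the origin and dilated by $\delta_{1/r_k}$, is uniformly close to $\mathfrak v^k_x$. We orient it by the unit $m$-vector close to $\tau^k_x$.

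By (3.3), this orientation does not depend on $x$. It is the same at levels $k$ and $k+1$, by (3.3) and because $\delta_2\tau^k_x=2^h\tau^k_x$. This proves items 1 and 2.

Next, there is $c>0$ such that, for large $k$,
$$\phi(B(y,r_k/4))\ge c\,r_k^h\qquad\text{whenever }(y,t)\in S_k\text{ and }y\in B(E,2r_k).$$
Otherwise we rescale along a sequence of counterexamples. The points converge to some $z\in\mathbb V$, and the measures converge to some $\nu\in\mathcal K$ with support $\mathbb V$. We obtain $\nu(U(z,1/8))=0$, which is impossible.

To prove item 3, take a maximal family of points in the projection of $S_k\cap(D\times[0,1])$ with mutual distances larger than $r_k/2$. The balls of radius $r_k/4$ about them are disjoint, which bounds their number. The balls of radius $r_k/2$ about them cover the projection, and each lies in some $B(x,\frac52r_k)$ with $x\in E$. ∎

Item 2 and compactness give a constant $C$ and numbers $\varepsilon_k\downarrow0$ with the following property. For every $x\in E$, consider the part of $(\Delta_{x,k}^{-1}\times\mathrm{id})(S_k)$ over $B(0,\frac52)$. Then
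$$\begin{gathered}\text{this part and its slices have volume at most }C,\\ \text{and each of its tangent spaces contains a vector within $\varepsilon_k$ of $\partial_t$.}\end{gathered}\tag{3.4}$$

### 3.3 Proof of Theorem 1.2

Fix a closed left-invariant $m$-form $\omega$ of weight $h$. Choose smooth functions $0\le\psi_k\le1$, equal to $1$ on $B(E,r_k)$ and supported in $B(E,2r_k)$, such that the gradients of $\psi_k\circ\Delta_{x,k}$ are uniformly bounded. They are obtained by mollifying the indicator of $B(E,\frac32r_k)$ on the right at scale $r_k/2$. Define signed measures
$$\lambda_k(f):=\int_{\Sigma_{k,0}}f\,\psi_k\,\omega .$$
Since $\Delta_{x,k}^*\omega=r_k^h\omega$, Proposition 3.2(3) and (3.4) give
$$|\lambda_k|(D)\le C\phi\big(B(D,r_k)\cap B(E,3r_k)\big)\qquad\text{for Borel sets }D. \tag{3.5}$$

*Step 1: comparing consecutive scales.* Let $f_0\in C_c^\infty(U(0,1))$, $x\in\mathbb G$ and $r\ge r_k$. Put $f(y)=f_0(\delta_{1/r}(x^{-1}y))$ and $\Psi_k=(1-t)\psi_k+t\psi_{k+1}$.

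Orient $S_k$ by $\mathrm dt$ and the orientation of the slices. The form $f\Psi_k\omega$ has compact support on $S_k$, and $\omega$ is closed. By Stokes' theorem and Proposition 3.2(1),
$$\lambda_{k+1}(f)-\lambda_k(f)=\int_{S_k}\Psi_k\,\mathrm df\wedge\omega+\int_{S_k}f\,\mathrm d\Psi_k\wedge\omega .$$
We estimate both integrals on the sets given by Proposition 3.2(3), after rescaling each set to unit size.

The rescaled $f$ has gradient at most $C(f_0)\,r_k/r$, and $\mathrm df\wedge\omega$ is annihilated by $\partial_t$. By (3.4), each set contributes at most $C(f_0)\,\varepsilon_k(r_k/r)\,r_k^h$ to the first integral.

The second integrand vanishes unless $r_k/2\le\operatorname{dist}(y,E)\le2r_k$, and each set contributes at most $C(f_0)\,r_k^h$ to it. Put
$$R_k:=\{y:\ r_k/4\le\operatorname{dist}(y,E)\le3r_k\}.$$
We obtain
$$|\lambda_{k+1}(f)-\lambda_k(f)|\le C(f_0)\Big(\varepsilon_k\frac{r_k}{r}\,\phi(B(x,2r))+\phi\big(B(x,2r)\cap R_k\big)\Big). \tag{3.6}$$

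*Step 2: the limit measure.* The sets $R_k$ are disjoint from $E$, and each point belongs to at most four of them. So the right side of (3.6) is summable in $k$.

Together with (3.5), this shows that $\lambda_k$ converges weakly to a measure $\lambda$ with $|\lambda|\le C\phi\llcorner E$. Write $\lambda=g_\omega\phi$ with $g_\omega$ bounded. Taking $r=r_k$ and summing (3.6) over the levels from $k$ on, we get
$$|\lambda(f)-\lambda_k(f)|\le C(f_0)\Big(\varepsilon_k\,\phi(B(x,2r_k))+\phi\big(B(x,2r_k)\setminus E\big)\Big). \tag{3.7}$$

*Step 3: blowing up.* Let $x\in E$ be a density point of $E$ and a Lebesgue point of $g_\omega$, for every $\omega$ in a basis of the closed left-invariant $m$-forms of weight $h$. Almost every point of $E$ has these properties.

Let $\nu\in\mathrm{Tan}_h(\phi,x)$, with support $\mathbb V$. Since $\nu_{0,s}=\nu$ for all $s$, the measure $\nu$ is also a limit of $\phi_{x,r_{k_i}}$ along dyadic radii. We may assume that $\tau^{k_i}_x\to\tau$. Orient $\mathbb V$ and $\xi(\nu)$ by $\tau$, and put $f_i=f_0\circ\Delta_{x,k_i}^{-1}$.

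We have $\psi_{k_i}=1$ on the support of $f_i$. So Proposition 3.2(2) and (2.3) give
$$r_{k_i}^{-h}\lambda_{k_i}(f_i)\to\omega(\xi(\nu))\int f_0\,d\nu .$$
Since $x$ is a Lebesgue point with finite upper density,
$$r_{k_i}^{-h}\lambda(f_i)\to g_\omega(x)\int f_0\,d\nu .$$
By (3.7), the two limits agree. Thus $\omega(\xi(\nu))=g_\omega(x)$ for every $\omega$ in the basis. The right side does not depend on $\nu$, so all the tangents at $x$ are homologous. Compactness and connectedness were noted in Section 2.2. ∎

## 4. Complemented and rigid tangents

We now deduce Theorem 1.3, starting with the algebraic statements.

### 4.1 Examples of rigid subgroups

**Lemma 4.1.** *Let $\nu,\nu'\in\mathfrak M(h)$ be homologous, with supports $\mathbb V,\mathbb V'$. If $\mathbb V$ is co-normal or has codimension one, then $\mathbb V'=\mathbb V$.*

*Proof.* In codimension one, all left-invariant $m$-forms are closed by Lemma 2.1. So $\xi(\nu')=\pm\xi(\nu)$.

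Now let $\mathfrak l$ be a graded ideal complementary to $\mathfrak v$. The projection $P:\mathfrak g\to\mathfrak v$ along $\mathfrak l$ is a graded homomorphism. Hence $\mathfrak v$ is generated by $\mathfrak v\cap V_1$. By (2.4), $P$ restricts to a graded isomorphism $\mathfrak v'\to\mathfrak v$.

Let $X\in\mathfrak v\cap V_1$, and let $X'\in\mathfrak v'\cap V_1$ satisfy $PX'=X$. Let $\eta$ be a volume form on $\mathfrak v$, and let $\alpha$ be a 1-form vanishing on $\mathfrak v+[\mathfrak g,\mathfrak g]$. Then $\alpha$ is closed, and $\iota_X\eta$ is closed on $\mathfrak v$ by Lemma 2.1. So $\alpha\wedge P^*(\iota_X\eta)$ is closed.

This form vanishes on $\mathfrak v$, hence also on $\mathfrak v'$. On $\mathfrak v'$ it equals $\alpha(X')P^*\eta$, so $\alpha(X')=0$. Since $\alpha$ is arbitrary, $X'\in\mathfrak v$, and therefore $X'=X$. Thus $\mathfrak v'$ contains the generators of $\mathfrak v$, and the two algebras have the same dimension. ∎

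In $\mathbb H^n$, write $[a,a']=\Omega(a,a')T$ for $a,a'\in V_1$, where $\Omega$ is a symplectic form. There are two kinds of homogeneous subgroups.

- *Horizontal* subgroups are the isotropic subspaces of $V_1$. They have $h\le n$ and are co-normal.
- *Vertical* subgroups are the spaces $W\oplus\mathbb RT$ with $W\subseteq V_1$. They have $h=\dim W+2$. A complement must be horizontal, so it can exist only if $\dim W\ge n$.

**Lemma 4.2** (compare [Vi])**.** *If $\dim W\ge n$, then $W\oplus\mathbb RT$ is complemented. The flat measures homologous to a given Haar measure of it are supported on at most two subgroups.*

*Proof.* In a suitable symplectic basis,
$$W=\operatorname{span}(X_1,\dots,X_{i+j},Y_1,\dots,Y_i).$$
The inequality $\dim W\ge n$ says that $n-i-j\le i$. The vectors $Y_{i+1},\dots,Y_{i+j}$, together with $X_{i+j+l}+X_l$ and $Y_{i+j+l}-Y_l$ for $1\le l\le n-i-j$, span an isotropic complement $L_0$ of $W$ in $V_1$.

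Let $p=\dim L_0$. Choose coordinates $(a,b,u)\in\mathbb R^p\times\mathbb R^p\times\mathbb R^{2n-2p}$ on $V_1$ in which $L_0=\{b=0,u=0\}$ and
$$\Omega((a,b,u),(a',b',u'))=a\cdot b'-a'\cdot b+\Omega(u,u').$$
By (2.4), every flat measure in the given class is supported on some $W'\oplus\mathbb RT$ with $W'=\{(Mb+Nu,b,u)\}$.

The subspace $L=\{(a,Sa,Ra)\}$ is isotropic whenever $S$ is symmetric and $R$ has rank at most one. So $\omega_L$ is closed. With a normalization independent of $W'$,
$$\frac{\omega_L(\xi)}{\omega_{L_0}(\xi)}=\det(I-MS-NR).$$
These determinants therefore depend only on the class.

Taking $S=0$ determines $N$. Taking $R=0$ and $S=aa^{\mathsf T}$ determines the symmetric part $G$ of $M$. Put $K=M-G$. Taking $R=0$ and $S=aa^{\mathsf T}+bb^{\mathsf T}$ then determines
$$(a\cdot Mb)(b\cdot Ma)=(a\cdot Gb)^2-(a\cdot Kb)^2 .$$
So the square of the polynomial $a\cdot Kb$ is determined, and $K$ is determined up to sign. ∎

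### 4.2 Proof of Theorem 1.3

Item 3 follows from Lemmas 4.1 and 4.2. For the other items, fix a point $x$ at which the conclusion of Theorem 1.2 holds.

*Proof of item 2.* Let $\mathbb V$ be a rigid tangent subgroup at $x$. The tangents with support $\mathbb V$ form a closed subset of $\mathrm{Tan}_h(\phi,x)$. By rigidity this subset is also open, so by connectedness it is the whole set.

If $\mathbb V$ is complemented, (2.4) shows that distinct positive multiples of its Haar measure are not homologous. Then $\phi_{x,r}$ converges as $r\to0$, and so does $\phi_{x,r}(B(0,1))$.

*Proof of item 1.* By (2.4), all the tangent subgroups at $x$ have the same complements. Fix a countable dense family $\mathcal L$ of homogeneous subgroups that contains a dense subset of the normal ones. The tangent subgroups at $x$ form a compact family, so some $\mathbb L\in\mathcal L$ is complementary to all of them. If they have a normal complement, $\mathbb L$ can be taken normal.

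The closed sets
$$E_j:=\{y:\ \phi(B(y,r))\ge r^h/j\ \text{ for }0<r<1/j\}$$
cover almost all of $\mathbb G$. Suppose that $x\in E_j$. We claim that for some $i$,
$$\operatorname{dist}(x^{-1}y,\mathbb L)\ge d(x,y)/i\qquad\text{for all }y\in E_j\cap U(x,1/i). \tag{4.1}$$
Otherwise choose a point $y_i$ violating (4.1) for each $i$, and put $s_i=d(x,y_i)$. Along a subsequence, $\delta_{1/s_i}(x^{-1}y_i)$ converges to some $z\in\mathbb L$ with $\|z\|=1$, and $\phi_{x,s_i}$ converges to a tangent $\nu$.

Since $y_i\in E_j$, we have $\nu(B(z,2s))\ge s^h/j$ for all $s>0$. So $z$ lies in a tangent subgroup, which contradicts complementarity.

For fixed $i,j,\mathbb L$, the points $x\in E_j$ satisfying (4.1) form a closed set. It is a countable union of compact sets of diameter less than $1/i$, and each of these satisfies (2.1).

Finally, suppose that $\mathbb L$ is normal. Let $\mathbb V$ be a complement of $\mathbb L$, and let $P:\mathbb G\to\mathbb V$ be the homomorphism with kernel $\mathbb L$. Then $x^{-1}y\in\mathbb L\,P(x^{-1}y)$, so
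$$\operatorname{dist}(x^{-1}y,\mathbb L)\le d(Px,Py).$$
Hence $P$ has a Lipschitz inverse on each of the compact sets above. ∎

## 5. Measures with flat and non-unique tangents

This section proves Theorems 1.4, 1.5 and 1.6. We corrugate a plane at a rapidly decreasing sequence of scales. Each corrugation turns the tangent by a small amount in a direction that homology does not see. The turns add up to an oscillation, while the remaining changes form an almost everywhere convergent series.

We work in three groups.

- $\mathbb H^2$, with $[X_1,Y_1]=[X_2,Y_2]=T$. Here $\kappa=2$, and we put $X=X_1$.
- Its subgroup $\mathbb H^1\times\mathbb R=\operatorname{span}(X_1,Y_1,X_2,T)$.
- The Engel group $\mathbb E$, with $\kappa=3$. We use coordinates $(x,u,p,q)$ and the product
$$(x,u,p,q)(x',u',p',q')=\big(x+x',\ u+u'+px'+\tfrac12qx'^2,\ p+p'+qx',\ q+q'\big).$$
The left-invariant fields $X=\partial_x+p\partial_u+q\partial_p$, $Y=\partial_q$, $Z=\partial_p$, $T=\partial_u$ have weights $1,1,2,3$.

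In each case $V_\kappa=\mathbb RT$ is central, and we put $h=\kappa+1$. Let $\mathsf x:\mathbb G\to\mathbb R$ be the homomorphism given by the $X$-coordinate, and let $\mathcal A=\{v\in V_1:\mathsf x(v)=1\}$.

For $v\in\mathcal A$ and $J>0$, let $\nu_{v,J}\in\mathfrak M(h)$ be the image of Lebesgue measure under
$$(s,s')\mapsto\exp(sv+s'JT).$$
Different vectors $v$ give different subgroups, and $\nu_{v,J}=J^{-1}\nu_{v,1}$.

**Proposition 5.1.** *On each of the three groups there is a nonzero $\mathscr P_h^*$-rectifiable measure with the following property. At almost every point, every tangent has the form $\nu_{v,J}$, and infinitely many vectors $v$ occur.*

*In $\mathbb H^2$, given any continuous function $\mathcal J:\mathcal A\to(0,\infty)$, we can also require that $J=\mathcal J(v)$ for all these tangents.*

### 5.1 Corrugations

We use coordinates $w=(\alpha,b)$ and $\beta$ on $\mathcal A$. In step two they are defined by
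$$v=X_1+\alpha Y_1+b(X_2+\beta Y_1)+\beta Y_2,$$
so that $\beta=0$ in $\mathbb H^1\times\mathbb R$. In $\mathbb E$ we write $v=X+bY$ and put $\alpha=\beta=0$.

Let $\mathcal Q=(0,1)^2$. Put $f_0(x,u)=\exp(xX+uJ_0T)$, where $J_0=\mathcal J(X)$ in $\mathbb H^2$ and $J_0=1$ in the other two groups.

For a smooth map $f:\mathbb R^2\to\mathbb G$ and a vector field $D$ on $\mathbb R^2$, we write $f^{-1}Df\in\mathfrak g$ for the left translate of the derivative. Call $f$ *admissible* if:

- $f=f_0$ outside a compact subset of $\mathcal Q$, and $\mathsf x(f(x,u))=x$;
- the $T$-component $J$ of $f^{-1}\partial_uf$ is positive;
- for some $p\in C_c^\infty(\mathcal Q)$, the field $D=\partial_x+p\partial_u$ satisfies $v:=f^{-1}Df\in V_1$.

In $\mathbb E$ we also require $f=(x,u,p,q)$ with $q=Dp$. Every such map with $p\in C_c^\infty(\mathcal Q)$ is admissible, since
$$f^{-1}Df=X+(Dq)Y,\qquad f^{-1}\partial_uf=T+p_uZ+q_uY. \tag{5.1}$$

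Given an admissible $f$, let $\psi$ solve $D\psi=0$ with $\psi(0,u)=u$, and put $\rho=\psi_u^{-1/\kappa}$. Since $p$ has compact support, $\log\rho$ is bounded and uniformly continuous.

A *corrugation of size $\varepsilon$* of $f$ is a family of admissible maps $f'$, indexed by small $\ell>0$, with the following properties. We use primes for the data of $f'$. First, $p'\to p$ uniformly as $\ell\to0$. Second, with $\varrho:=\ell\rho$, at every point
$$\begin{gathered}d(f,f')\le\varepsilon\varrho,\qquad|v'-v|+|J'-J|\le\varepsilon,\\ |\pi_i(f'^{-1}\partial_uf')|\le\varepsilon\varrho^{\,i-\kappa}\quad\text{for }i<\kappa.\end{gathered} \tag{5.2}$$

In the next lemma, $C$ depends only on the group, its distance, and upper bounds for $|v|$, $J$ and $1/J$. The terms $O(\ell^j)$ are uniform on $\mathbb R^2$, but their constants may depend on $f$ and on all the other data.

**Lemma 5.2.** *Let $f$ be admissible and let $0<t\le1/2$.*

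1. *(Turning.) Let $\sigma=\pm1$ and $c\in C_c^\infty(\mathcal Q)$ with $0\le c\le1$. There is a corrugation of size $Ct^{1/6}$ with*
$$w'=w+tc^\kappa\big((0,\sigma)+\zeta_\ell\big)+O(\ell),\qquad\beta'=\beta+O(\ell),\qquad J'=J+O(\ell).$$
*Here $\zeta_\ell$ is smooth, $|\zeta_\ell|\le7$, and $\zeta_\ell\to0$ weakly in $L^2(\mathcal Q)$ as $\ell\to0$.*
2. *(Scaling.) Let $\mathbb G=\mathbb H^2$ and $g\in C_c^\infty(\mathcal Q)$ with $|g|\le t$. There is a corrugation of size $Ct^{1/6}$ with*
$$v'=v+O(\ell),\qquad J'=(1+g)J+O(\ell).$$

*Proof.* **The groups of step two.** Let $a_1,a_2:\mathbb R^2\to V_1\cap\ker\mathsf x$ be smooth, compactly supported in $\mathcal Q$, and bounded by $C\sqrt t\,\rho$. Put
$$\theta=\ell^{-2}\psi,\qquad A=a_1\cos\theta+a_2\sin\theta,\qquad\dot A=-a_1\sin\theta+a_2\cos\theta .$$
Set $a=\ell A$ and $f'=f\exp(a)$. Then
$$f'^{-1}\mathrm df'=f^{-1}\mathrm df+[f^{-1}\mathrm df,a]+\mathrm da-\tfrac12[a,\mathrm da].$$
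Since $D\theta=0$, we have $Da=O(\ell)$. Also $\partial_ua=\ell^{-1}\rho^{-2}\dot A+O(\ell)$ and $\Omega(A,\dot A)=\Omega(a_1,a_2)$. Hence
$$\begin{aligned}
\pi_1(f'^{-1}Df')&=v+O(\ell),&\qquad \pi_2(f'^{-1}Df')&=\big(\ell\,\Omega(v,A)+O(\ell^2)\big)T,\\
\pi_1(f'^{-1}\partial_uf')&=\ell^{-1}\rho^{-2}\dot A+O(1),&\qquad J'&=J-\tfrac12\rho^{-2}\Omega(a_1,a_2)+O(\ell).
\end{aligned}$$
For both choices of $a_1,a_2$ below, $J'\ge J/3$ when $\ell$ is small. We can then cancel the $T$-component of $f'^{-1}Df'$ by adding a multiple of $\partial_u$ to $D$. So $f'$ is admissible, with $p'=p-\ell\,\Omega(v,A)/J'+O(\ell^2)$ and
$$v'=v-\frac{\Omega(v,A)}{\rho^2J'}\,\dot A+O(\ell).$$
These formulas give (5.2) with $\varepsilon=C\sqrt t$ for small $\ell$.

Put $e=X_2+\beta Y_1$ and, in $\mathbb H^2$, $e'=Y_2-bY_1$. Then
$$\Omega(v,Y_1)=\Omega(e,e')=1,\qquad\Omega(v,e)=\Omega(v,e')=\Omega(Y_1,e)=0 .$$

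For item 1, take $a_1=\sqrt{2tJ}\,c\rho\,Y_1$ and $a_2=-\sigma\sqrt{2tJ}\,c\rho\,e$. Then $J'=J+O(\ell)$ and
$$v'=v+tc^2\big(\sin2\theta\;Y_1+\sigma(1+\cos2\theta)\,e\big)+O(\ell).$$
This is the claimed formula, with $\zeta_\ell=(\sin2\theta,\sigma\cos2\theta)$.

For item 2, choose $c\in C_c^\infty(\mathcal Q)$ with $0\le c\le1$ and $c=1$ on the support of $g$. Take $a_1=\sqrt{2tJ}\,c\rho\,e$ and $a_2=-\sqrt{2J/t}\,g\rho\,e'$. Then $\Omega(v,A)=0$ and $\Omega(a_1,a_2)=-2J\rho^2g$, as required.

**The Engel group.** Put $g=-\sigma(2t)^{1/3}c$, and let $\Xi$ solve $D\Xi=g/\rho$ with $\Xi(0,u)=0$. Define
$$\theta=\ell^{-3}\psi+\ell^{-1}\Xi,\qquad p'=p+g\varrho^2\cos\theta,\qquad D'=\partial_x+p'\partial_u,\qquad q'=D'p',$$
and $f'=(x,u,p',q')$. Since $\theta_u=\varrho^{-3}+\ell^{-1}\Xi_u$, we have
$$D'\theta=g\varrho^{-1}(1+\cos\theta)+\ell\,g\rho^2\Xi_u\cos\theta .$$
Therefore
$$q'=q-g^2\varrho\,(1+\cos\theta)\sin\theta+\ell^2G,$$
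where $G$ is a polynomial in $\ell$, $\cos\theta$ and $\sin\theta$ with coefficients in $C_c^\infty(\mathcal Q)$. In particular $D'G=O(\ell^{-1})$ and $G_u=O(\ell^{-3})$. Differentiating once more gives
$$\begin{aligned}b'=D'q'&=b-g^3(1+\cos\theta)(\cos\theta+\cos2\theta)+O(\ell)\\&=b+\sigma tc^3\,(1+3\cos\theta+3\cos2\theta+\cos3\theta)+O(\ell).\end{aligned}$$
This is the claimed formula, with $\zeta_\ell=\big(0,\sigma(3\cos\theta+3\cos2\theta+\cos3\theta)\big)$.

Moreover, $d(f,f')\le C(|p'-p|^{1/2}+|q'-q|)$, and
$$|p'_u|\le|g|\varrho^{-1}+O(1),\qquad|q'_u|\le2g^2\varrho^{-2}+O(\ell^{-1}).$$
By (5.1), these bounds give (5.2) with $\varepsilon=Ct^{1/6}$ for small $\ell$.

**Weak convergence.** In all cases, $\zeta_\ell$ is a fixed trigonometric polynomial in $\theta$ with no constant term. On $\mathcal Q$, the derivative $\theta_u$ is bounded below by a positive multiple of $\ell^{-\kappa}$, and $\theta_{uu}=O(\ell^{-\kappa})$. One integration by parts in $u$ against a test function shows that $\zeta_\ell\to0$ weakly. ∎

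### 5.2 The iteration

Let $0<\eta\le1/100$ and $t_j=\eta/j$. Since $\sum t_j=\infty$, we can choose signs $\sigma_j$ such that the sums $B_j=\sum_{i\le j}\sigma_it_i$ stay in $[-1,1]$ and have both $1$ and $-1$ as limit points.

Fix two smooth cutoffs with values in $[0,1]$. The function $\chi_0\in C_c^\infty(\mathcal Q)$ equals $1$ on a square of area $3/4$. The function $\chi(w)$ equals $1$ for $|w|\le2$ and vanishes for $|w|\ge3$.

Starting from $f_0$, we proceed in stages $j=1,2,\dots$. Stage $j$ is a turning step with parameters $t_j$, $\sigma_j$ and $c_j=\chi_0\,\chi(w)$, where $w$ belongs to the current map. In $\mathbb H^2$ it is followed by a scaling step, described below.

Number all the steps consecutively by $k$. Write $f_k,v_k,J_k,p_k,\varrho_k$ for the resulting data, and $\varepsilon_k$ for the size of step $k$. At step $k$ we take $\ell$ so small that:

- **(a)** the change in $p$, and the errors in $w$, $\beta$ and $\log J$ caused by the terms $O(\ell)$ of Lemma 5.2, are at most $\eta2^{-k}$;
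- **(b)** $\sup\varrho_k\le\frac12\inf\varrho_{k-1}$, where $\varrho_0=1$;
- **(c)** $v_{k-1}$, $J_{k-1}$ and $\log\varrho_k$ oscillate by at most $\varepsilon_k$ on every Euclidean disc of radius $k\sup\varrho_k$.

Condition (c) can be met because $v_{k-1}$, $J_{k-1}$ and $\log\rho$ are uniformly continuous and do not depend on $\ell$.

The main term of a turning step has size at most $8\eta$, and it vanishes where $|w|\ge3$. With (a), this gives
$$|w_k|\le4,\qquad|\beta_k|\le1,\qquad|p_k|\le1$$
everywhere. In the two four-dimensional groups we also have $|\log J_k|\le\eta$.

*The scaling steps in $\mathbb H^2$.* We arrange that $\sup|\mathcal J(v)/J-1|\le\eta2^{-j}$ at the end of stage $j$. Initially this supremum is zero.

Let $m_j$ be its value just after the turning step of stage $j$. That step changes $v$ by at most $Ct_j$, and $\mathcal J$ is uniformly continuous on the compact range of the $v_k$. So $m_j\to0$, and $m_j\le1/4$ for all $j$ if $\eta$ was chosen small enough in terms of $\mathcal J$.

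The function $\mathcal J(v)/J-1$ is continuous and compactly supported in $\mathcal Q$. We apply Lemma 5.2(2) with $t=m_j+t_j$, with $g$ a close smooth approximation of this function, and with $\ell$ small. This restores the required bound. It follows that
$$J_k-\mathcal J(v_k)\to0\quad\text{uniformly.} \tag{5.3}$$

In all three groups, the pairs $(v_k,J_k)$ stay in a fixed compact subset of $\mathcal A\times(0,\infty)$. So the constant in Lemma 5.2 is the same at every step, and $\varepsilon_k\to0$.

*Control of the fluctuations.* We impose one more condition on $\ell$ in the turning steps. Regard $\mathcal Q$ as a probability space, with expectation $\mathbf E$, and let $Z_j=t_jc_j^\kappa\zeta_\ell$ be the fluctuation at stage $j$. Let $\mathcal F_0$ be the trivial partition.

Given a partition $\mathcal F_{j-1}$ into finitely many dyadic squares, the weak convergence in Lemma 5.2 lets us choose $\ell$ so that
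$$|\mathbf E[Z_j|\mathcal F_{j-1}]|\le\eta2^{-j}.$$
We then refine $\mathcal F_{j-1}$ to a partition $\mathcal F_j$ with $|Z_j-\mathbf E[Z_j|\mathcal F_j]|\le\eta2^{-j}$.

**Lemma 5.3.** *There is a Borel set $\mathcal G\subseteq\mathcal Q$ of area at least $1/2$ on which $\limsup b_k\ge1/2$ and $\liminf b_k\le-1/2$.*

*Proof.* The functions $d_j=\mathbf E[Z_j|\mathcal F_j]-\mathbf E[Z_j|\mathcal F_{j-1}]$ are martingale differences. They satisfy $\|d_j\|_{L^2}\le7t_j$ and $|Z_j-d_j|\le2\eta2^{-j}$. By Kolmogorov's maximal inequality, the set where
$$\sup_j\Big|\sum_{i\le j}d_i\Big|>\frac14$$
has area at most $16\cdot49\sum_jt_j^2<1/4$.

Let $\mathcal G$ be the complement of this set in $\{\chi_0=1\}$, and fix a point of $\mathcal G$. If $c_1=\dots=c_j=1$ there, then at the end of stage $j$,
$$|w-(0,B_j)|\le\tfrac14+3\eta<\tfrac12 .$$
So $|w|\le2$ and $c_{j+1}=1$. By induction, the estimate holds at every stage. ∎

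### 5.3 Blow-ups of the limit surface

By (5.2) and (b), the maps $f_k$ converge uniformly to a continuous map $f$, and pointwise
$$d(f,f_k)\le2\varrho_{k+1}\sup_{l>k}\varepsilon_l . \tag{5.4}$$

Let $z_i=(x_i,u_i)\in\mathbb R^2$ and $r_i\to0$. Define $k_i$ by
$$\varrho_{k_i+1}(z_i)<r_i\le\varrho_{k_i}(z_i).$$
Then $k_i\to\infty$, because each $\varrho_k$ has a positive infimum. Let $s\mapsto(x_i+s,\gamma_i(s))$ be the integral curve of $\partial_x+p_{k_i}\partial_u$ through $z_i$, and put
$$\Lambda_i(s,s')=\big(x_i+r_is,\ \gamma_i(r_is)+r_i^\kappa s'\big).$$
This is a diffeomorphism of $\mathbb R^2$ with Jacobian $r_i^h$.

**Lemma 5.4.** *If $(v_{k_i},J_{k_i})(z_i)\to(v,J)$, then locally uniformly in $(s,s')$,*
$$\delta_{1/r_i}\big(f(z_i)^{-1}f(\Lambda_i(s,s'))\big)\to\exp(sv+s'JT).$$

*Proof.* Fix $R$, write $k=k_i$, and let $\mathcal D_i=\Lambda_i([-R,R]^2)$. Since $|p_k|\le1$, the set $\mathcal D_i$ lies in the Euclidean disc of radius $3Rr_i$ about $z_i$. By (c) and (5.2), for large $i$ we have $r_i\le2\varrho_k$ on $\mathcal D_i$, and $(v_k,J_k)\to(v,J)$ uniformly on $\mathcal D_i$.

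Put $G_i=\delta_{1/r_i}\big(f_k(z_i)^{-1}f_k\circ\Lambda_i\big)$. Then $G_i(0,0)=0$, and
$$(G_i^{-1}\partial_sG_i)(s,0)=v_k(\Lambda_i(s,0))\to v .$$
By the last bound in (5.2),
$$G_i^{-1}\partial_{s'}G_i=\sum_{l=1}^\kappa r_i^{\kappa-l}\,\pi_l(f_k^{-1}\partial_uf_k)\circ\Lambda_i\to JT .$$
Both limits are uniform on $[-R,R]^2$. Integrating first in $s$ and then in $s'$ gives $G_i\to\exp(sv+s'JT)$ uniformly.

It remains to replace $f_k$ by $f$. We claim that $\varrho_{k+1}\le2r_i$ on $\mathcal D_i$ for large $i$. This is clear if $r_i\ge\sup\varrho_{k+1}$. Otherwise $\mathcal D_i$ lies in a disc of radius $3R\sup\varrho_{k+1}$, and (c) at step $k+1$ gives $\varrho_{k+1}\le2\varrho_{k+1}(z_i)<2r_i$ there. By (5.4), we conclude that $d(f,f_k)=o(r_i)$ on $\mathcal D_i$. ∎

*Proof of Proposition 5.1.* There is $c_0>0$ such that
$$d(f(x,u),f(x,u'))\ge c_0|u-u'|^{1/\kappa}\qquad\text{whenever }|u-u'|\le c_0. \tag{5.5}$$
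Otherwise, take pairs $(x_i,u_i)$, $(x_i,u_i')$ violating (5.5) with $c_0=1/i$. Apply Lemma 5.4 along a subsequence, with $r_i=|u_i-u_i'|^{1/\kappa}$ and $(s,s')=(0,\pm1)$. This gives $\|\exp(\pm JT)\|=0$, which is false.

Choose an open interval $I$ of length at most $c_0$ such that $\mathcal R=(0,1)\times I$ meets $\mathcal G$ in positive area. Let $\phi$ be the image under $f$ of Lebesgue measure on $\mathcal R$. The map $f$ is injective on $\overline{\mathcal R}$, by (5.5) and because $\mathsf x(f(x,u))=x$.

Fix $z\in\mathcal R$ and $r_i\to0$, and use the notation above with $z_i=z$. Pass to a subsequence along which $(v_{k_i},J_{k_i})(z)\to(v,J)$. For $F\in C_c(\mathbb G)$,
$$\int F\,d\phi_{f(z),r_i}=\int_{\Lambda_i^{-1}(\mathcal R)}F\Big(\delta_{1/r_i}\big(f(z)^{-1}f(\Lambda_i(s,s'))\big)\Big)\,ds\,ds'.$$
We check that the integrand is supported in a fixed bounded set.

Where the integrand is nonzero, $s$ is bounded, because it is the $\mathsf x$-coordinate of the argument of $F$. For such $s$ and large $i$, the point $\Lambda_i(s,0)$ lies in $\mathcal R$. By Lemma 5.4, its image is within a bounded multiple of $r_i$ of $f(z)$. Applying (5.5) to $\Lambda_i(s,0)$ and $\Lambda_i(s,s')$ now bounds $s'$.

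Every bounded set lies in $\Lambda_i^{-1}(\mathcal R)$ for large $i$. So Lemma 5.4 gives $\phi_{f(z),r_i}\rightharpoonup\nu_{v,J}$.

Thus every point of $f(\mathcal R)$ is flat, and each tangent at $f(z)$ is $\nu_{v,J}$ for a limit point $(v,J)$ of $(v_k,J_k)(z)$. Every limit point occurs, as one sees by taking the radii $\varrho_k(z)$. In $\mathbb H^2$, (5.3) gives $J=\mathcal J(v)$.

For $z\in\mathcal G\cap\mathcal R$, Lemma 5.3 provides two different vectors $v$, and hence infinitely many by connectedness. It remains to restrict $\phi$ to the image of a compact subset of $\mathcal G\cap\mathcal R$ of positive area. This does not change the blow-ups at almost any point of that image. ∎

### 5.4 Proofs of Theorems 1.4, 1.5 and 1.6

*Proof of Theorem 1.4.* Take the measures of Proposition 5.1. Their tangent subgroups are of the form $\operatorname{span}(v,T)$ with $v\in\mathcal A$. In $\mathbb H^1\times\mathbb R$ these subgroups are normal, and the horizontal subgroup $\operatorname{span}(Y_1,X_2)$ is complementary to all of them. In $\mathbb E$, the abelian subgroup $\operatorname{span}(Y,Z)$ is complementary to all of them. ∎

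These examples agree with Theorem 1.2. The oscillating parts of the tangent bivectors are multiples of $X_2\wedge T$ and $Y\wedge T$. Up to sign, these are the boundaries of $X_1\wedge Y_1\wedge X_2$ and $X\wedge Y\wedge Z$.

Counterexamples pass to larger groups in two ways. First, a counterexample in a homogeneous subgroup is a counterexample in the whole group.

Second, let $\pi:\mathbb G\to\mathbb G'$ be a surjective homogeneous homomorphism, whose kernel $\mathbb K$ has homogeneous dimension $h_0$. Fix a Haar measure on $\mathbb K$. For a Radon measure $\phi$ on $\mathbb G'$, define $\pi^*\phi$ by
$$\int F\,d\pi^*\phi=\int_{\mathbb G'}\int_{\mathbb K}F(yn)\,dn\,d\phi(y\mathbb K).$$
The operation $\pi^*$ is weakly continuous. It takes Haar measures of $\mathbb V$ to Haar measures of $\pi^{-1}(\mathbb V)$, and preimages of $\phi$-null sets are $\pi^*\phi$-null. A change of variables gives
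$$(\pi^*\phi)_{y,r}=\pi^*(\phi_{\pi(y),r}),$$
with exponent $h+h_0$ on the left and $h$ on the right.

So if $\pi(y)$ is a flat point of $\phi$, then $y$ is a flat point of $\pi^*\phi$, and its tangents are the measures $\pi^*\nu$ with $\nu\in\mathrm{Tan}_h(\phi,\pi(y))$. In particular, counterexamples lift from quotients.

*Proof of Theorem 1.6.* If $h\le2$, every homogeneous subgroup of homogeneous dimension $h$ is horizontal or is the centre. Horizontal subgroups are rigid by Lemma 4.1. The centre is rigid because it is the only one-dimensional subgroup with $h=2$. If $h\ge n+2$, every subgroup is rigid by Lemma 4.2. In both cases Theorem 1.3(2) gives the criterion.

Now let $3\le h\le n+1$. Then $\mathbb H^n$ contains the subgroup
$$\operatorname{span}(X_1,Y_1,X_2,Y_2,X_3,\dots,X_{h-1},T)\cong\mathbb H^2\times\mathbb R^{h-3}.$$
Let $\pi$ be its projection onto $\mathbb H^2$. With $B(0,1)$ the unit ball of the given distance on $\mathbb H^n$, define
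$$\mathcal J(v):=(\pi^*\nu_{v,1})(B(0,1)).$$
This function is positive and continuous. Let $\phi_0$ be the corresponding measure on $\mathbb H^2$ from Proposition 5.1, and put $\phi=\pi^*\phi_0$.

Then $\phi$ is $\mathscr P_h^*$-rectifiable in $\mathbb H^n$, with infinitely many tangent subgroups at almost every point. At almost every point, each tangent has the form $\mathcal J(v)^{-1}\pi^*\nu_{v,1}$, and so it gives mass one to $B(0,1)$. Hence $\phi_{x,r}(B(0,1))\to1$ almost everywhere. ∎

*Proof of Theorem 1.5.* In an abelian group every subgroup is co-normal, so the criterion holds. For $\mathbb H^1$, it holds in every dimension by Theorem 1.6. Let $\mathbb G$ be any other Carnot group.

Suppose first that $\dim V_1\ge3$. Take the quotient by a hyperplane of $V_2$ together with all the higher layers. The result is a group of step two with a one-dimensional second layer. Choose horizontal vectors $X_1,Y_1$ in it with $[X_1,Y_1]\ne0$. Since $\dim V_1\ge3$, some nonzero horizontal vector commutes with both. So the quotient contains $\mathbb H^1\times\mathbb R$ as a homogeneous subgroup.

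Suppose now that $\dim V_1=2$. Then $\mathbb G$ has step at least three. Its quotient by a hyperplane of $V_3$ together with all the higher layers has layers of dimensions $2,1,1$, so it is the Engel group.

In both cases, a measure from Theorem 1.4 gives a counterexample in $\mathbb G$. ∎
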